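\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[hmargin=2.5cm,vmargin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{mThm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\G}{\mathrm{G}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\CP}[1]{\mathbb{C}P^{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Asymptotically conical $\G$-manifolds\\ with arbitrarily large Betti numbers}
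\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct simply connected, asymptotically conical (AC) manifolds with holonomy $\G$ which have arbitrarily large Betti numbers and deform in families of arbitrarily large dimension. Another AC example has only one Killing field up to scale. The new manifolds are resolutions of finite quotients of a Bryant--Salamon manifold. The analysis takes place on the product with a circle, where vanishing of the torsion is an unobstructed equation for an anti-self-dual 4-form. As a further application, we obtain infinitely many complete manifolds with holonomy $\G$ and Euclidean volume growth which have no Killing fields.
\end{abstract}

\section{Introduction}

The exceptional group $\G$ is the only special holonomy group of irreducible, simply connected, Ricci-flat manifolds of odd dimension. This article is about \textit{asymptotically conical} (AC) $\G$-manifolds, whose end approaches the cone over a compact nearly K\"ahler 6-manifold at a polynomial rate. They are the local models used to smooth isolated conical singularities \cite{Kar,FHN3,SS}, and so they play the part in dimension 7 that \textit{asymptotically locally Euclidean} (ALE) Calabi--Yau manifolds play in even dimensions.

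Few of them are known. Bryant--Salamon \cite{BS} found three in 1989, on $\Lambda^2_-S^4$, $\Lambda^2_-\CP{2}$ and $S^3\times\R^4$. Foscolo--Haskins--Nordstr\"om \cite{FHN2} added an infinite sequence on plane bundles over $S^2\times S^3$. To our knowledge these and their free quotients are all the examples in the literature. They share three features: the Betti numbers $b^2$ and $b^3$ are at most 1, the only continuous parameter is the scale, and the universal cover has cohomogeneity one. Karigiannis--Lotay \cite{KL} proved that there are no further examples whose link is one of the homogeneous nearly K\"ahler manifolds $\CP{3}$, $\SU(3)/T^2$, $S^3\times S^3$. It has remained open whether any of the three features holds for all AC $\G$-manifolds. Complete $\G$-metrics with complicated topology and many moduli were constructed in \cite{FHN1}, but their volume growth is not Euclidean. We show that all three features fail.

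\begin{mThm*}
\begin{compactenum}[(i)]
\item For every $k\geq1$ there is a simply connected AC manifold $M_k$ with holonomy $\G$ and
\[
b^2(M_k)=k,\qquad b^3(M_k)=k+1.
\]
The cohomology classes of AC torsion-free $\G$-structures on $M_k$ with the same asymptotic cone contain a non-empty open cone in $H^3(M_k,\R)$. In particular, the metrics depend on at least $k$ parameters modulo scaling and isometry.
\item There is a simply connected AC manifold with holonomy $\G$ whose space of Killing fields is 1-dimensional.
\item There are simply connected, complete manifolds with holonomy $\G$, Euclidean volume growth and arbitrarily large $b^2$ which have no non-zero Killing field.
\end{compactenum}
\end{mThm*}

The general statement behind this is Theorem \ref{thm-precise}. We divide an AC $\G$-manifold by a finite group whose fixed point sets are curves, and resolve the quotient by inserting a family of ALE Calabi--Yau 3-folds along each curve. For (i) and (ii) the point is that $S^3\times\R^4$ has many finite symmetry groups which act freely at infinity but fix circles in the zero section.

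To remove the torsion of the glued structure we use the idea underlying Lehmann's deformation theory of AC Spin(7)-manifolds \cite{Leh}. Nearby Spin(7)-structures are parametrised by anti-self-dual 4-forms, and the linearised equation is solved by Hodge theory, because the exterior derivative of a co-exact 4-form is also that of an anti-self-dual one. Lehmann shows that this works on weighted spaces larger than $L^2$, and explains why it can fail on smaller ones. We apply it in $L^2$ itself, to circle-invariant forms on $S^1\times M$. There the Hodge projection is orthogonal, so the estimates are uniform as the resolution degenerates and need no information about the end. An integration by parts then shows that the circle splits off, which brings us back to dimension 7.

Several other ingredients are borrowed. The use of anti-self-dual forms, and the combination of a global $L^2$-estimate with local estimates, go back to Joyce's existence theorems on compact manifolds \cite{Joy96,Joy00}. Joyce also resolved circles of quotient singularities in flat orbifolds, and Joyce--Karigiannis \cite{JK} treated compact curved orbifolds with singularities of codimension 4. Non-compact $\G$ gluing constructions with other asymptotics appear in \cite{KN,FHN3}. Multiplying by a circle in order to work with a larger holonomy group was used by Chan \cite{Chan} for Calabi--Yau 3-folds. Biquard--Minerbe \cite{BM} obtained gravitational instantons by resolving quotients of known ones. Free quotients of $S^3\times S^3$ were studied by Cort\'es--V\'asquez \cite{CV}.

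The manifolds in (iii) are not AC, since the singular curves run off to infinity. We do not know whether there is an AC manifold with holonomy $\G$ and no Killing field.

\section{Preliminaries}

\subsection{$\G$- and Spin(7)-geometry}

We follow the conventions of \cite[Chapter 10]{Joy00}, where the facts in this subsection can be found. A $\G$-structure $\varphi$ on a 7-manifold $M$ induces a metric $g$ and an orientation. It is torsion-free if and only if $d\varphi=0$ and $d{*\varphi}=0$, and then $g$ is Ricci-flat. In this case the restricted holonomy group either is $\G$ or fixes a vector. A Calabi--Yau 3-fold $(X,\omega,\Omega)$ gives the torsion-free structure
\begin{equation}\label{product}
\varphi=ds\wedge\omega+\Re\Omega,\qquad *\varphi=\tfrac12\omega^2-ds\wedge\Im\Omega
\end{equation}
on $\R\times X$. For flat $\C^3$ we write $\omega_0,\Omega_0,\varphi_0$ and $\psi_0=*\varphi_0$.

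A 4-form on an 8-manifold is \textit{admissible} if it defines a Spin(7)-structure. An admissible form $\Phi$ is parallel for its own metric if and only if it is closed. We need two algebraic facts. First, the 2-forms in $\Lambda^2_{21}\cong\mathfrak{spin}(7)$ satisfy
\begin{equation}\label{two-forms}
\beta\wedge\beta\wedge\Phi=-|\beta|^2\,\mathrm{vol}.
\end{equation}
Second, if $K$ is a unit vector, then $\varphi'=K\lrcorner\Phi$ is a $\G$-structure on $K^\perp$ and
\begin{equation}\label{split}
\Phi=K^\flat\wedge\varphi'+*_{\varphi'}\varphi'.
\end{equation}

The anti-self-dual 4-forms are tangent to the set of admissible forms at $\Phi$, and the normal space $\Lambda^4_{27}$ consists of self-dual forms. As in \cite[Section 2.1]{Leh}, the inverse function theorem gives for each small anti-self-dual $\zeta$ a decomposition
\[
\Phi+\zeta=\Pi(\zeta)+\Theta(\zeta),
\]
where $\Pi(\zeta)$ is admissible and $\Theta(\zeta)\in\Lambda^4_{27}$. The maps $\Pi$ and $\Theta$ are smooth and Spin(7)-equivariant, and $\Theta$ and its derivative vanish at $0$.

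Now let $\varphi$ be a $\G$-structure on $M$ and let $\theta$ be the coordinate on $S^1=\R/\Z$. Then $\Phi=d\theta\wedge\varphi+*\varphi$ is admissible on $S^1\times M$, with metric $d\theta^2+g$. From here on $*$ is the Hodge star of $M$. Every $S^1$-invariant 4-form is $d\theta\wedge\beta_1+*\beta_2$ for 3-forms $\beta_1,\beta_2$ on $M$. It is self-dual if $\beta_1=\beta_2$ and anti-self-dual if $\beta_1=-\beta_2$. For a small 3-form $\eta$ we may therefore write
\[
\zeta_\eta:=d\theta\wedge\eta-*\eta,\qquad \Theta(\zeta_\eta)=d\theta\wedge Q(\eta)+*Q(\eta).
\]
Here $Q$ is a smooth $\G$-equivariant map of 3-forms with $Q(0)=0$ and $DQ|_0=0$. With this notation
\begin{equation}\label{Pi}
\Pi(\zeta_\eta)=d\theta\wedge\big(\varphi+\eta-Q(\eta)\big)+*\big(\varphi-\eta-Q(\eta)\big).
\end{equation}

\subsection{AC $\G$-manifolds and their finite quotients}

Let $\Sigma$ be a compact, connected, nearly K\"ahler 6-manifold which does not have constant curvature. The cone $C=(0,\infty)\times\Sigma$ carries a torsion-free $\G$-structure $\varphi_C$ with metric $g_C=dr^2+r^2g_\Sigma$. This metric is real analytic and has holonomy $\G$ \cite{Bar}.

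\begin{definition}
A complete manifold $N$ with a torsion-free $\G$-structure $\varphi_N$ is \textit{AC with link $\Sigma$ and rate} $\nu<0$ if the complement of a compact set is identified with $(R,\infty)\times\Sigma$ so that
\[
|\nabla^j(\varphi_N-\varphi_C)|=O(r^{\nu-j})\quad\text{for all } j\geq0 .
\]
When we say that a compact group \textit{acts} on $N$, we mean that it preserves $\varphi_N$ and acts on the end through automorphisms of $\Sigma$. We extend $r$ to a smooth invariant function $r\geq1$ on $N$.
\end{definition}

\begin{definition}\label{def-good}
Let a finite group $\Gamma$ act on $N$, and let $S\subset N$ be the set of points with non-trivial stabiliser. We call $\Gamma$ \textit{good} if
\begin{compactenum}[(a)]
\item every component of the fixed point set of an element $\gamma\neq1$ is 1-dimensional,
\item the stabiliser of every point is cyclic,
\item for every component of $S$, the subgroup which maps it to itself is abelian.
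\end{compactenum}
\end{definition}

Suppose that (a) and (b) hold and that $p\in S$ has stabiliser $\Z_m$. By (a), all non-trivial elements of $\Z_m$ fix the same line in $T_pN$. They act on its orthogonal complement $\C^3$ as elements of $\SU(3)$ without the eigenvalue 1. An involution in $\SU(3)$ does have this eigenvalue, so $m$ is odd. It follows that $S$ is a disjoint union of geodesics, along each of which the stabiliser is constant. On the end, $S$ consists of the rays over finitely many points of $\Sigma$. Thus $S$ has finitely many components, and each is a circle or a properly embedded line. If $L$ is a component, then the subgroup preserving $L$, divided by $\Z_m$, acts freely on $L$. This quotient is trivial for a line, so that (c) is automatic. For a circle it is a cyclic group of rotations.

\subsection{ALE Calabi--Yau 3-folds}

Let $\Z_m\subset\SU(3)$ act freely on $\C^3\setminus\{0\}$, and let $H$ be its centraliser in $\SU(3)$. The group $H$ is connected. The Hilbert scheme of $\Z_m$-orbits is a projective, toric, crepant resolution
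\[
\pi\colon X\to\C^3/\Z_m
\]
by \cite{Nak}, and the actions of $H$ and of the dilations lift to it. $X$ is simply connected and has no real cohomology in odd degrees. Its Betti numbers $b^2$ and $b^4$ count the group elements of age 1 and 2 \cite{IR}. Inversion exchanges these two sets, so
\begin{equation}\label{betti-X}
b^2(X)=b^4(X)=\tfrac12(m-1),\qquad b^6(X)=0.
\end{equation}
The form $\Omega=\pi^*\Omega_0$ extends to a holomorphic volume form on $X$. As $\pi$ is projective, $X$ admits ALE K\"ahler metrics.

\begin{theorem}[{\cite[Theorem 3.3]{Joy01}, see also \cite{vC}}]\label{ALE}
Each ALE K\"ahler class on $X$ contains a unique Ricci-flat ALE K\"ahler form $\omega$. Outside a compact set, $\omega=\omega_0+dd^cu$ with $|\nabla^ju|=O(|z|^{-4-j})$ for all $j\geq0$.
\end{theorem}

We fix one such $\omega$. Since $H$ acts trivially on cohomology, uniqueness shows that it preserves $\omega$. After averaging it also preserves $u$.

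\section{Small torsion can be removed}

In this section $M$ is any connected, non-compact 7-manifold. We say that a smooth $\G$-structure $\varphi$ has \textit{$\Lambda$-bounded geometry} if its metric is complete, the injectivity radius is at least $\Lambda^{-1}$, and $|\nabla^j\Rm|+|\nabla^j\varphi|\leq\Lambda$ for $j\leq4$. Such a metric has infinite volume. Let $\mathcal B$ be the Banach space of 3-forms with finite norm
\[
\|\beta\|:=\|\beta\|_{W^{1,2}}+\|\beta\|_{C^{1,1/2}} .
\]
Until the end of the proof of the next theorem, constants depend only on $\Lambda$.

\begin{theorem}\label{perturbation}
For every $\Lambda$ there are $\varepsilon,C>0$ with the following property. Let $\varphi$ be a closed $\G$-structure with $\Lambda$-bounded geometry, let $\Psi$ be a smooth closed 4-form, and suppose that $\sigma:=\varphi-*\Psi$ satisfies $\|\sigma\|\leq\varepsilon$. Then there is a smooth exact 3-form $\xi$ with $\|\xi\|\leq C\|\sigma\|$ such that $\varphi+\xi$ is a torsion-free $\G$-structure. Every diffeomorphism which preserves $\varphi$ and $\Psi$ also preserves $\xi$.
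\end{theorem}

\subsection{The linear equation}

Let $\mathcal E$ be the $L^2$-closure of the exterior derivatives of compactly supported smooth 2-forms, and let $P$ be the orthogonal projection onto $\mathcal E$. The following lemma says that the exterior derivative remains surjective after restriction to anti-self-dual forms, with a uniform bound.

\begin{lemma}\label{linear}
For $\beta_1,\beta_2\in\mathcal B$ set $\eta=\mathcal R(\beta_1,\beta_2):=\beta_1-P(\beta_1+\beta_2)$. Then
\[
d\zeta_\eta=d(d\theta\wedge\beta_1+*\beta_2),\qquad \|\eta\|\leq C(\|\beta_1\|+\|\beta_2\|).
\]
\end{lemma}

\begin{proof}
Put $\beta=\beta_1+\beta_2$. The form $P\beta$ is weakly closed and $\beta-P\beta$ is weakly co-closed. Hence
\[
d\theta\wedge\beta_1+*\beta_2-\zeta_\eta=d\theta\wedge P\beta+*(\beta-P\beta)
\]
is closed. Moreover $(d+d^*)P\beta=d^*\beta$. On concentric balls $B\subset 2B$ of a fixed small radius, interior regularity for $d+d^*$ gives
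\begin{align*}
\|P\beta\|_{W^{1,2}(B)}&\leq C\big(\|d^*\beta\|_{L^2(2B)}+\|P\beta\|_{L^2(2B)}\big),\\
\|P\beta\|_{C^{1,1/2}(B)}&\leq C\big(\|d^*\beta\|_{C^{0,1/2}(2B)}+\|P\beta\|_{L^2(2B)}\big).
\end{align*}
Cover $M$ by such balls so that the balls $2B$ have bounded multiplicity. Sum the squares of the first inequality and take the supremum of the second. Since $\|P\beta\|_{L^2}\leq\|\beta\|_{L^2}$, we obtain $\|P\beta\|\leq C\|\beta\|$.
\end{proof}

\subsection{The non-linear equation}

\begin{proof}[Proof of Theorem \ref{perturbation}]
\textbf{Step 1: a torsion-free Spin(7)-structure.}
In local $\G$-frames, which can be chosen with uniformly bounded derivatives, $Q$ is a fixed smooth map vanishing to second order at $0$. For small $\eta,\eta'\in\mathcal B$ we thus have
\[
\|Q(\eta)-Q(\eta')\|\leq C(\|\eta\|+\|\eta'\|)\,\|\eta-\eta'\| .
\]
By Lemma \ref{linear}, if $\varepsilon$ is small, the map
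\[
\eta\mapsto\mathcal R\big(Q(\eta),Q(\eta)-\sigma\big)
\]
is a contraction of a closed ball of radius $C\|\sigma\|$ in $\mathcal B$. Let $\eta$ be its fixed point. By uniqueness, $\eta$ is invariant under all symmetries of $\varphi$ and $\Psi$.

As $\varphi$ and $\Psi$ are closed, $d\Phi=d{*\sigma}$. Lemma \ref{linear} gives $d\zeta_\eta=d\Theta(\zeta_\eta)-d{*\sigma}$. Therefore the admissible form
\[
\tilde\Phi:=\Pi(\zeta_\eta)=\Phi+\zeta_\eta-\Theta(\zeta_\eta)
\]
is closed. By \eqref{Pi} this means that
\begin{equation}\label{elliptic}
(d+d^*)\eta=(d-d^*)Q(\eta)+d^*\sigma .
\end{equation}
The right-hand side has the form $A(\eta)\nabla\eta+F(x,\eta)$, with $A$ and $F$ smooth and $A(0)=0$. For small $\varepsilon$ the system is elliptic, so the $C^{1,1/2}$-solution $\eta$ is smooth. Hence $\tilde\Phi$ is a smooth, $S^1$-invariant, torsion-free Spin(7)-structure.

Set
\[
\xi:=\eta-Q(\eta)=P\big(\sigma-2Q(\eta)\big).
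\]
Then $\|\xi\|\leq C\|\sigma\|$. As an element of $\mathcal E$, the closed form $\xi$ pairs to zero with every compactly supported closed 4-form. By Poincar\'e duality it is exact.

\textbf{Step 2: the circle splits off.}
Let $K=\partial_\theta$, and use the metric of $\tilde\Phi$ in this step. It is uniformly equivalent to $d\theta^2+g$. Since $K$ preserves the parallel form $\tilde\Phi$, it is a Killing field and $dK^\flat=2\nabla K^\flat$ lies in $\Lambda^2_{21}$. Write $K^\flat=d\theta+\lambda$. Pointwise, $\lambda$ is a smooth function of $\eta$ which vanishes at $\eta=0$. So $\lambda$ and $d\lambda=dK^\flat$ are in $L^2$.

Choose compactly supported functions $0\leq f_i\leq1$ on $M$ with $f_i\to1$ pointwise and $\sup|df_i|\to0$. By \eqref{two-forms} and Stokes' theorem,
\[
\int f_i\,|d\lambda|^2\,\mathrm{vol}
=-\int f_i\,d\lambda\wedge d\lambda\wedge\tilde\Phi
=\int df_i\wedge\lambda\wedge d\lambda\wedge\tilde\Phi\longrightarrow0 .
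\]
Thus $K$ is parallel. The constant $|K|^2-1=\lambda(K)$ is square-integrable on a manifold of infinite volume, so $|K|=1$.

By \eqref{Pi} we have $K\lrcorner\tilde\Phi=\varphi+\xi=:\tilde\varphi$. Identifying $K^\perp$ with $TM$, formula \eqref{split} reads
\[
\tilde\Phi=K^\flat\wedge\tilde\varphi+*_{\tilde\varphi}\tilde\varphi .
\]
The forms $\tilde\Phi$, $K^\flat$ and $\tilde\varphi$ are closed. Hence so is $*_{\tilde\varphi}\tilde\varphi$, and $\tilde\varphi$ is torsion-free.
\end{proof}

\subsection{Decay of the solution}

\begin{proposition}\label{decay}
In the situation of Theorem \ref{perturbation}, consider a collection of balls $B(x,R)$ on which $\sigma=0$. Suppose that for the rescaled metrics $R^{-2}g$ on these balls the injectivity radius is uniformly bounded below and each derivative of the curvature is uniformly bounded. Then there are a compact set and constants $C_j$ such that
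\[
|\nabla^j\xi|(x)\leq C_jR^{-7/2-j}\qquad(j\geq0)
\]
for all balls of the collection which do not meet this compact set.
\end{proposition}

\begin{proof}
As $\eta\in L^2\cap C^1$, we have $|\eta|\to0$ at infinity. On each of our balls $\varphi$ is closed and co-closed, hence parallel. There \eqref{elliptic} becomes
\[
(d+d^*)\eta=A(\eta)\nabla\eta .
\]
Rescale $g$ by $R^{-2}$ and $\varphi,\eta$ by $R^{-3}$. This preserves the equation and the pointwise norm of $\eta$, and the $L^2$-norm of $\eta$ on the resulting unit ball is at most $R^{-7/2}\|\eta\|$. For a cut-off function $f$ and $1<p<\infty$, the $L^p$-estimate for $d+d^*$ gives
\[
\|\nabla(f\eta)\|_{L^p}\leq C_p\sup|A(\eta)|\,\|\nabla(f\eta)\|_{L^p}+C_{p,f}\|\eta\|_{L^p(\operatorname{supp}f)} .
\]
If the ball lies far enough out, the first term on the right can be absorbed. We use this for finitely many exponents, from $p=2$ to some $p>7$, alternating with the Sobolev inequality and shrinking the ball. The result is a bound $CR^{-7/2}$ for a H\"older norm of $\eta$. The coefficients $A(\eta)$ are then controlled in this H\"older norm, and Schauder estimates bound each derivative of $\eta$ at $x$ by $C_jR^{-7/2}$. Scaling back and using $\xi=\eta-Q(\eta)$ gives the claim.
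\end{proof}

\section{Construction of the resolutions}

Let $(N,\varphi_N)$ be a simply connected AC $\G$-manifold with link $\Sigma$ and rate $\nu$, and let $\Gamma$ be good. We also fix a compact connected group $Z$, possibly trivial, such that $\Gamma\times Z$ acts on $N$.

\subsection{The approximate solution}

Let $L$ be a component of $S$ with stabiliser $\Z_m$. Parametrise it by arc length $s\in\R$ and let $\varrho(s)$ be the value of $r$ at the corresponding point. Then $|\partial_s^j\varrho|\leq C_j\varrho^{1-j}$, and if $L$ is a line, $\varrho$ grows linearly in $|s|$. A parallel $\SU(3)$-frame of the normal bundle and the exponential map give Fermi coordinates $(s,z)\in\R\times\C^3$. Put $\rho=|z|$. For small $c>0$ they identify a neighbourhood of the image of $L$ in $N/\Gamma$ with the tube
\[
\{\rho<c\,\varrho(s)\}\subset\R\times\C^3/\Z_m
\]
if $L$ is a line. If $L$ is a circle, we must also divide by a map
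\begin{equation}\label{monodromy}
(s,z)\mapsto(s+\ell,A_Lz),
\end{equation}
and $A_L\in H$ by Definition \ref{def-good} (c). A single $c$ works along the whole of $L$, and makes the tubes disjoint, because on the end $S$ consists of distinct rays and the metric is asymptotic to $g_C$. The group $Z$ preserves $L$ and acts by maps $(s,z)\mapsto(s+s_0,Bz)$ with $B\in H$.

\begin{lemma}\label{Fermi}
On the tube there are $Z$-invariant forms $\alpha,\beta$ with $\varphi_N-\varphi_0=d\alpha$, $*\varphi_N-\psi_0=d\beta$ and
\[
|\nabla^j\alpha|+|\nabla^j\beta|\leq C_j\,\rho^{3-j}\varrho^{-2}.
\]
\end{lemma}

\begin{proof}
Since $L$ is a geodesic and the frame is parallel, the Christoffel symbols vanish along $\{z=0\}$. As $\varphi_N$ is parallel, $\varphi_N-\varphi_0$ and its first derivatives vanish there. Let $\delta_\mu(s,z)=(s,\mu z)$, let $E=\rho\,\partial_\rho$, and put
\[
\alpha=\int_0^1\delta_\mu^*\big(E\lrcorner(\varphi_N-\varphi_0)\big)\,\frac{d\mu}{\mu}.
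\]
This is an invariant primitive, and it is $O(\rho^3)$. Rescale the part of the tube near $s=s_1$ by $\varrho(s_1)^{-1}$. Because $N$ is AC, each derivative of the coefficients of $\varphi_N$, and hence of $\alpha$, is then bounded independently of $s_1$. Taylor's theorem and scaling back give the estimate. The same argument applies to $\beta$.
\end{proof}

Let $t>0$ be small. We define the \textit{resolution} $M$ of $N/\Gamma$ by replacing each tube with its preimage under
\[
\R\times X\to\R\times\C^3/\Z_m,\qquad(s,x)\mapsto(s,t\pi(x)),
\]
again divided by the lift of \eqref{monodromy} if $L$ is a circle. $M$ is a smooth manifold with a $Z$-action, and its diffeomorphism type does not depend on $t$. Let $\varphi^X_t$ and $\psi^X_t$ be the forms \eqref{product} for $(X,t^2\omega,t^3\Omega)$. They descend to the resolved tube because $A_L\in H$. We have
\[
\omega-\omega_0=d(d^cu),\qquad \omega^2-\omega_0^2=d\big(d^cu\wedge(\omega+\omega_0)\big).
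\]
So by Theorem \ref{ALE}, where $\rho/t$ is large, there are invariant forms $\alpha_t,\beta_t$ with
\begin{equation}\label{ALE-primitives}
\varphi^X_t-\varphi_0=d\alpha_t,\qquad\psi^X_t-\psi_0=d\beta_t,\qquad|\nabla^j\alpha_t|+|\nabla^j\beta_t|\leq C_j\,t^6\rho^{-5-j}.
\end{equation}

We interpolate at the radius
\[
w(s)=t^{3/4}\varrho(s)^{1/4},
\]
where the two errors have the same size. Note that $t\ll w\ll\varrho$. Choose a smooth function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and put $\chi_t=\chi(\rho/w)$. On the \textit{neck} $\{w\leq\rho\leq2w\}$ set
\[
\varphi_t=\varphi_0+d\big(\chi_t\alpha+(1-\chi_t)\alpha_t\big),\qquad
\Psi_t=\psi_0+d\big(\chi_t\beta+(1-\chi_t)\beta_t\big).
\]
Extend these forms by $(\varphi^X_t,\psi^X_t)$ over $\{\rho\leq w\}$, and by $(\varphi_N,*\varphi_N)$ over the rest of $M$. They are smooth, closed and $Z$-invariant.

\begin{proposition}\label{approx}
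For small $t$ the form $t^{-3}\varphi_t$ is a $\G$-structure with $\Lambda$-bounded geometry, where $\Lambda$ is independent of $t$. For the pair $(t^{-3}\varphi_t,t^{-4}\Psi_t)$ the form $\sigma$ is supported in the necks and satisfies $\|\sigma\|\leq Ct^{1/4}$.
\end{proposition}

\begin{proof}
We have $|\nabla^j\chi_t|\leq C_jw^{-j}$ and $w^2\varrho^{-2}=t^6w^{-6}=(t/\varrho)^{3/2}$. By Lemma \ref{Fermi} and \eqref{ALE-primitives}, on the neck
\begin{equation}\label{neck}
|\nabla^j(\varphi_t-\varphi_0)|+|\nabla^j(\Psi_t-\psi_0)|\leq C_j\,(t/\varrho)^{3/2}w^{-j}.
\end{equation}
In particular $\varphi_t$ is a $\G$-structure, and its metric is complete.

Now rescale lengths by $t^{-1}$. Inside the necks the structure is the fixed product $\R\times X$, or its quotient by a map which translates $\R$ by $\ell/t$. On the necks it is close to flat by \eqref{neck}. Outside them the curvature and its derivatives tend to zero with $t$. In the last two regions the injectivity radius is bounded below, because the distance to the singular set is at least $t^{-1/4}$ and $\Z_m$ acts freely on $S^5$. This proves the first claim.

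Off the necks $\Psi_t=*\varphi_t$. On them \eqref{neck} shows that, for the rescaled structure,
\[
|\nabla^j\sigma|\leq C_j(t/\varrho)^{3/2}(t/w)^j\leq C_j(t/\varrho)^{3/2}.
\]
Hence $\|\sigma\|_{C^2}\leq Ct^{3/2}$. The cross-section of a neck has volume $O(w^6)$ before rescaling, so
\[
\|\sigma\|^2_{W^{1,2}}\leq C\,t^{-7}\sum_L\int(t/\varrho)^3w^6\,ds=C\,t^{1/2}\sum_L\int\varrho^{-3/2}\,ds .
\]
Each integral is over a circle, or over a line along which $\varrho$ grows linearly. It is finite in both cases.
\end{proof}

We fix $t$ so small that Theorem \ref{perturbation} applies. After scaling back, we obtain a $Z$-invariant torsion-free $\G$-structure
\[
\varphi=\varphi_t+\xi
\]
on $M$, with $\xi$ exact. Its metric $g$ is uniformly equivalent to that of $\varphi_t$, hence complete.

\subsection{Topology}

Let $L_1,\dots,L_l$ be the singular curves of $N/\Gamma$, with groups $\Z_{m_i}$ and resolutions $X_i$. Cohomology has real coefficients, and $\tilde H^*$ is reduced cohomology.

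\begin{lemma}\label{topology}
Let $\Gamma'\subset\Gamma$ be generated by the elements which have a fixed point. Then $\pi_1(M)\cong\Gamma/\Gamma'$ and
\[
H^*(M)\cong H^*(N)^\Gamma\oplus V,\qquad V=\bigoplus_iH^*(L_i)\otimes\tilde H^*(X_i).
\]
If all $L_i$ are circles, the classes in $V$ have compactly supported representatives.
\end{lemma}

\begin{proof}
Let $U\subset N/\Gamma$ be a union of slightly smaller closed tubes and $\tilde U\subset M$ its preimage under the blow-down map. As $H$ is connected, the components of $\tilde U$ are homotopy equivalent to $L_i\times X_i$, while those of $U$ retract to $L_i$. Since $X_i$ is simply connected, van Kampen's theorem gives $\pi_1(M)\cong\pi_1(N/\Gamma)$. This group is $\Gamma/\Gamma'$ by Armstrong's theorem \cite{Arm}.

The link $S^5/\Z_{m_i}$ is a rational homology sphere. Therefore, every class in $\tilde H^*(X_i)$ has an $H$-invariant representative supported near the exceptional set. Pulling these back to the tube, and wedging with $ds$ if $L_i$ is a circle, extends each class in $V\subset H^*(\tilde U)=H^*(U)\oplus V$ to $M$ with support in $\tilde U$. In particular, the connecting map of the pair $(M,\tilde U)$ vanishes on $V$. Excision gives $H^*(M,\tilde U)\cong H^*(N/\Gamma,U)$. The five lemma, applied to the long exact sequences of the two pairs, now shows that $H^*(N/\Gamma)\oplus V\to H^*(M)$ is an isomorphism.
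\end{proof}

\subsection{Holonomy and symmetries}

Let $\Sigma^\circ\subset\Sigma$ be the complement of the finitely many points with non-trivial stabiliser, and let $W=(1,2)\times\Sigma^\circ/\Gamma$. Dilate a compact subset of $W$ by a large factor $R$. The result stays at a distance comparable to $R$ from the necks, because $w=O(R^{1/4})$ there. So $\varphi_t=\varphi_N$ near it, and Proposition \ref{decay} applies with balls of radius comparable to $R$. We conclude that
\begin{equation}\label{blow-down}
R^{-2}g\longrightarrow g_C\quad\text{in }C^\infty_{\mathrm{loc}}(W)\text{ as }R\to\infty ,
\end{equation}
where $g$ is pulled back by the dilation. In particular $g$ has Euclidean volume growth.

\begin{lemma}\label{holonomy}
Let $g$ be the metric of any torsion-free $\G$-structure on $M$ satisfying \eqref{blow-down}.
\begin{compactenum}[(i)]
\item The holonomy group of $g$ is $\G$.
\item Suppose that $\Sigma$ is homogeneous and simply connected, and let $\mathfrak z$ be the Lie algebra of $\Gamma$-invariant Killing fields on $\Sigma$. Then the space of Killing fields of $g$ has dimension at most $\dim\mathfrak z$.
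\end{compactenum}
\end{lemma}

\begin{proof}
\textbf{(i):} Otherwise the restricted holonomy group fixes a vector. Then on a fixed small ball in $W$ each metric $R^{-2}g$ has a parallel unit vector field. A subsequence converges to a parallel unit vector field for $g_C$ on that ball. This is impossible, since $g_C$ is real analytic with holonomy $\G$.

\textbf{(ii):} Let $q$ be the dimension in question and fix $x_0\in W$. A Killing field $Y$ is determined by $Y$ and $\nabla Y$ at one point. For each $R$ choose a basis of Killing fields which is orthonormal for $|Y(x_0)|^2+|\nabla Y(x_0)|^2$, computed with $R^{-2}g$ on $W$. Along any path, the pair $(Y,\nabla Y)$ solves a linear ODE whose coefficients are given by the curvature. By \eqref{blow-down} a subsequence therefore converges to $q$ independent Killing fields of $g_C$ on the connected manifold $W$.

Each of these preserves $|\Rm|$, which is a non-zero constant multiple of $r^{-2}$. So it preserves $r$ and commutes with $\nabla r=\partial_r$. It therefore comes from a $\Gamma$-invariant Killing field on $\Sigma^\circ$. Local Killing fields on a simply connected real analytic manifold extend globally \cite{Nom}, so we obtain $q$ independent elements of $\mathfrak z$.
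\end{proof}

\subsection{Summary}

\begin{theorem}\label{thm-precise}
Let $N$ be a simply connected AC $\G$-manifold with link $\Sigma$ and rate $\nu$, and let $\Gamma$ be a good finite group acting on $N$. Let $k$ be the sum of $\frac12(m_i-1)$ over the singular circles of $N/\Gamma$, and $k'$ the corresponding sum over the singular lines. Then the resolution $M$ carries a torsion-free $\G$-structure $\varphi$ whose metric is complete, has holonomy $\G$ and has Euclidean volume growth. Furthermore:
\begin{compactenum}[(i)]
\item $\pi_1(M)\cong\Gamma/\Gamma'$, and $b^j(M)-b^j(N/\Gamma)$ equals $k+k'$ for $j=2,4$, equals $k$ for $j=3,5$, and is zero otherwise.
\item Suppose that $\Sigma$ is homogeneous and simply connected, that the identity component $G$ of its isometry group acts on $N$, and that $\Gamma\subset G$. Then $\varphi$ can be chosen so that the Lie algebra of Killing fields on $M$ is the centraliser $\mathfrak z$ of $\Gamma$ in the Lie algebra of $G$.
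\item If $\Gamma$ acts freely on $\Sigma$, then $(M,\varphi)$ is AC with link $\Sigma/\Gamma$ and rate $\max(\nu,-\frac72)$. Moreover, for every $\mu>0$ and every sufficiently small $v\in V\cap H^3(M)$, the class $\mu([\varphi]+v)$ is represented by a torsion-free $\G$-structure with all the properties listed here.
\end{compactenum}
\end{theorem}

\begin{proof}
Existence follows from Theorem \ref{perturbation} and Proposition \ref{approx}. The volume growth and the holonomy follow from \eqref{blow-down} and Lemma \ref{holonomy}. Part (i) is Lemma \ref{topology} together with \eqref{betti-X}. For (ii), take $Z$ to be the identity component of the centraliser of $\Gamma$ in $G$. It preserves $\varphi$, so $\mathfrak z$ embeds in the Killing fields of $M$, and Lemma \ref{holonomy} gives equality.

In case (iii) all singular curves are circles, so $\varphi_t=\varphi_N$ and $\sigma=0$ outside a compact set. Proposition \ref{decay} gives $|\nabla^j\xi|=O(r^{-7/2-j})$. Hence $\varphi$ is AC with the stated rate, and in particular it has bounded geometry.

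By Lemma \ref{topology} and averaging, a basis of $V\cap H^3(M)$ is represented by $Z$-invariant, compactly supported, closed forms $\kappa_1,\dots,\kappa_k$. For small $a\in\R^k$ apply Theorem \ref{perturbation} to the pair
\[
\Big(\varphi+\sum_i a_i\kappa_i,\ *_\varphi\varphi\Big).
\]
Its form $\sigma$ is compactly supported and has norm $O(|a|)$. We obtain a $Z$-invariant torsion-free structure in the class $[\varphi]+\sum a_i[\kappa_i]$. It is AC with the same cone and rate by Proposition \ref{decay}, so Lemma \ref{holonomy} applies to it. Finally, multiplying an AC structure by $\mu$ gives an AC structure with the same cone, after composing the chart at infinity with a dilation.
\end{proof}

\section{Examples: quotients of the Bryant--Salamon manifolds}

\subsection{Quotients of $S^3\times\R^4$}

Regard $N=S^3\times\R^4$ as a subset of $\mathbb H\times\mathbb H$. The group $G=\Sp(1)^3/\{\pm(1,1,1)\}$ acts by
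\[
[a,b,c]\cdot(x,y)=(axb^{-1},\,cyb^{-1}).
\]
The Bryant--Salamon structure $\varphi_N$ is $G$-invariant, and it is AC with rate $-3$ and link $\Sigma=S^3\times S^3$. It restricts to the volume form on the zero section $S^3\times\{0\}$; see \cite{BS,AW,KL}. The identity component of the isometry group of $\Sigma$ is $G$ \cite{MS}.

Two unit quaternions are conjugate if and only if they have the same real part. So $[a,b,c]$ has a fixed point on the zero section if and only if $\Re a=\Re b$. It has a fixed point on $\Sigma$, or equivalently off the zero section, if and only if $\Re a=\Re b=\Re c$.

\begin{lemma}\label{criterion}
Let $\Gamma\subset G$ be finite. Suppose that no non-trivial element satisfies $\Re a=\Re b=\Re c$, and that no non-trivial element has the form $[1,1,c]$. Then $\Gamma$ is good and acts freely on $\Sigma$.
\end{lemma}

\begin{proof}
By the first assumption, all fixed points lie in the zero section. By the second, the action on the zero section embeds $\Gamma$ in $\SO(4)$. The fixed point set in $S^3$ of a non-trivial element of $\SO(4)$ is empty or a great circle, which proves (a).

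The stabiliser of a point embeds in $\SO(3)$. It contains no involution, because an involution fixing a vector lies in a conjugate of $\SU(3)$ and so has a 3-dimensional fixed space. Subgroups of $\SO(3)$ of odd order are cyclic, which proves (b).

As noted after Definition \ref{def-good}, the subgroup preserving a singular circle acts on it by rotations. It therefore embeds in $\SO(2)\times\SO(2)$, which proves (c).
\end{proof}

\begin{corollary}\label{cor-S3}
For $\Gamma$ as in Lemma \ref{criterion}, the resolution $M$ of $N/\Gamma$ has
\[
(b^1,b^2,b^3,b^4,b^5,b^6)=(0,k,k+1,k,k,0).
\]
There is a non-empty open cone in $H^3(M)$ each of whose classes is represented by an AC structure with holonomy $\G$, rate $-3$, link $\Sigma/\Gamma$ and Killing algebra $\mathfrak z$. Homothetic metrics account for at most countably many rays of this cone.
\end{corollary}

\begin{proof}
The Betti numbers follow from Theorem \ref{thm-precise} (i). On the end, $\varphi$ differs from $\varphi_N$ by an exact form. The integral of $\varphi_N$ over $S^3\times\{y\}$ is the volume of the zero section. So $[\varphi]$ restricts non-trivially to the end, whereas the classes in $V$ restrict to zero. Hence $H^3(M)=\R[\varphi]\oplus(V\cap H^3(M))$, and the classes in Theorem \ref{thm-precise} (iii) form an open cone.

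A metric with holonomy $\G$ determines its parallel 3-form up to a factor. So a homothety between two of our metrics maps one class to a multiple of the other. Diffeomorphisms act on $H^3(M)$ through a countable group, because they preserve the integral lattice. This proves the last claim.
\end{proof}

\begin{proof}[Proof of the Main Theorem, (i) and (ii)]
\textbf{(i):} Let $n=2k+1$ and $\tau=e^{2\pi i/n}$, and let $\Gamma\cong\Z_n$ be generated by $[\tau,\tau,1]$. It satisfies the assumptions of Lemma \ref{criterion}. Every non-trivial element fixes exactly the circle $\{(e^{is},0)\}$. So $\Gamma'=\Gamma$, and there is one singular circle, with $m=n$. Corollary \ref{cor-S3} gives the manifold $M_k$. Its Killing algebra is $\mathfrak u(1)^2\oplus\mathfrak{sp}(1)$, which is too small for an action of cohomogeneity one.

\textbf{(ii):} Let $I^*\subset\Sp(1)$ be the binary icosahedral group. It has an outer automorphism $h\mapsto h'$ which exchanges its two irreducible 2-dimensional representations. Thus $\Re h'$ is the Galois conjugate of $\Re h\in\mathbb Q(\sqrt5)$. With $\tau=e^{2\pi i/5}$ put
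\[
\Gamma=\{[\tau^j,h,h']\mid j\in\Z_5,\ h\in I^*\}\cong\Z_5\times I^* .
\]
If $\Re\tau^j=\Re h=\Re h'$, this number is rational, so $j=0$ and $h=1$. If $(\tau^j,h)=\pm(1,1)$, then again $j=0$ and $h=1$. So Lemma \ref{criterion} applies.

The normal subgroup $\Gamma'$ contains an element $(\tau,h)$ with $h$ of order 5. The only proper normal subgroups of $I^*$ are central. Taking commutators with $I^*$ therefore shows that $I^*\subset\Gamma'$, and then $\Gamma'=\Gamma$. Thus $M$ is simply connected. Since $I^*$ fixes no non-zero element of $\mathfrak{sp}(1)$, we have $\mathfrak z=\mathfrak u(1)$, and Corollary \ref{cor-S3} finishes the proof.
\end{proof}

\begin{remark}
By \cite{KL}, for generic rates slightly larger than $-3$ the moduli space of AC $\G$-structures is smooth, and its dimension is $b^3_{\mathrm{cs}}(M)$ plus the rank of the restriction map from $H^3(M)$ to the cohomology of the link. In Corollary \ref{cor-S3} this number is $k+1$. So our families have the full dimension of the moduli space. We have not used this fact.
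\end{remark}

\subsection{Quotients of $\Lambda^2_-\CP{2}$}

The Bryant--Salamon structure on $N=\Lambda^2_-\CP{2}$ is invariant under $G=\mathrm{PSU}(3)$ and is AC. Its link is the unit sphere bundle, which is the manifold $\SU(3)/T^2$ of flags in $\C^3$ \cite{BS,KL}. Again $G$ is the identity component of the isometry group of the link \cite{MS}.

\begin{proof}[Proof of the Main Theorem, (iii)]
Let $p\equiv1\bmod3$ be prime, choose $q$ with $1+q+q^2\equiv0\bmod p$, and put $\tau=e^{2\pi i/p}$. Let $\Gamma\cong\Z_p\rtimes\Z_3$ be generated by $\mathrm{diag}(\tau,\tau^q,\tau^{q^2})$ and the cyclic permutation of the coordinates. This subgroup of $\SU(3)$ acts irreducibly on $\C^3$ and embeds in $G$.

Every non-trivial element has three distinct eigenvalues. For the diagonal elements this holds because $1,q,q^2$ are distinct modulo $p$. The others have order 3 and trace zero. So every non-trivial element fixes exactly three points of $\CP{2}$, and exactly two flags over each of them. Its fixed point set in $N$ consists of three lines, one in each of the corresponding fibres.

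No point of $\CP{2}$ is fixed by all of $\Gamma$, and the proper subgroups of $\Gamma$ are cyclic. Hence $\Gamma$ is good, and $\Gamma'=\Gamma$. The three lines with stabiliser $\Z_p$ form one orbit. The $3p$ lines with stabiliser of order 3 form three orbits. Thus $k=0$ and $k'=\frac12(p-1)+3$.

By Theorem \ref{thm-precise}, the resolution is simply connected with
\[
b^2(M)=1+k'=\tfrac12(p+7),
\]
and it carries a complete metric with holonomy $\G$ and Euclidean volume growth. Its Killing algebra is the centraliser of $\Gamma$ in $\mathfrak{su}(3)$, which is zero by Schur's lemma. There are infinitely many primes $p\equiv1\bmod 3$, so $b^2(M)$ is unbounded.
\end{proof}

\end{document}
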